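\documentclass[11pt]{article}
\usepackage{latexsym,amsfonts,amsmath}
\newcommand\bbox{\hfill\quad\rule{4pt}{8pt}\bigbreak}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\step}[2]{\par\medskip\noindent(#1) {\em #2}\par\medskip\noindent}
\newcommand{\R}{\mathbb{R}}

\title{Reachability labels and excluded minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A ``reachability labelling'' of a digraph gives each vertex a string of bits, in such a way that the strings
of $u$ and $v$ alone tell whether there is a directed path from $u$ to $v$. Thorup showed in 2004 that planar
digraphs with $n$ vertices have labels of length $O(\log^2 n)$, and it has been asked whether $O(\log n)$ is
enough. For digraphs that exclude a general fixed minor, separators give labels of length $O(\sqrt n)$.

We prove that $O(\log n)$ bits suffice for every fixed excluded minor. This is best possible.
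As a consequence, reachability queries in such digraphs can be answered in constant time from a data structure of
linear size.
\end{abstract}

\section{Introduction}

All graphs and digraphs here are finite. Loops and parallel edges with the same direction are irrelevant to us, and we discard
them when they arise. When we speak of a minor or a drawing of a digraph, we mean one of its underlying graph.
A vertex $u$ {\em reaches} $v$ if there is a directed path, possibly of length zero, from $u$ to $v$.
Logarithms are to base two.

A class of digraphs has {\em labels of length $f(n)$} if there is a function $\Phi$ with the following property. The vertices of each
$n$-vertex digraph in the class can be given binary strings $\ell(v)$ of length at most $f(n)$, such that $u$ reaches $v$
if and only if $\Phi(\ell(u),\ell(v))=1$. The vertices of a directed path need distinct labels, so about $\log n$
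bits are necessary even for paths. Thorup~\cite{thorup} proved:

\begin{thm}\label{thorup}
Planar digraphs have labels of length $O(\log^2 n)$.
\end{thm}

Later Holm, Rotenberg and Thorup~\cite{hrt} found a data structure for planar digraphs that has $O(n\log n)$ bits in total
and answers reachability queries in constant time. It is not a labelling, and that left the following question, which is posed
for instance in~\cite{bmt}.

\begin{thm}\label{planarq}
{\bf Question:} Do planar digraphs have labels of length $O(\log n)$?
\end{thm}

One way to obtain such labels is to find boundedly many linear orders of the vertices, such that whether $u$ reaches $v$
depends only on how $u$ and $v$ compare in each order. For a poset, the least number of orders needed is its {\em Boolean
dimension}~\cite{np}. Felsner, M\'esz\'aros and Micek~\cite{fmm} bounded this when the cover graph has bounded tree-width, and
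Blake, Micek and Trotter~\cite{bmt} bounded it when the cover graph is planar and there is a unique minimal element.
We shall use the second result, in the following form.

\begin{thm}\label{bmt}
Let $G$ be an acyclic planar digraph with a vertex that reaches all others. Then there are ten linear orders of $V(G)$ such that
whether $u$ reaches $v$ is a function of the set of those orders in which $u\le v$.
\end{thm}

It is suggested in~\cite{fmm} that Boolean dimension might be bounded whenever the cover graph excludes a fixed minor.
The corresponding question about labels is:

\begin{thm}\label{minorq}
{\bf Question:} For fixed $h$, do the digraphs with no $K_h$ minor have labels of length $O(\log n)$?
\end{thm}

With adjacency in place of reachability, this is well understood~\cite{dujmovic}. For reachability, the best published bound that we know is
$O(\sqrt n)$, which comes from applying the separator theorem of Alon, Seymour and Thomas~\cite{ast} recursively.
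Our main result answers \ref{minorq}, and hence \ref{planarq}. It allows us to label only some of the vertices.

\begin{thm}\label{mainthm}
For every $h$ there exist $c$ and a function $\Phi$ with the following property. Let $G$ be a digraph with no $K_h$ minor, and let
$R$ be a set of $n\ge 2$ vertices of $G$. Then there are binary strings $\ell(v)\;(v\in R)$, of length at most $c\log n$, such that for all $u,v\in R$,
$u$ reaches $v$ if and only if $\Phi(\ell(u),\ell(v))=1$.
\end{thm}

The labels are easy to decode, and so the space and query bounds of~\cite{hrt} extend to all proper minor-closed classes.
(We do not consider construction time.)

\begin{thm}\label{oracle}
For fixed $h$, every $n$-vertex digraph with no $K_h$ minor has a data structure of $O(n)$ words that answers reachability queries in
constant time, on a random-access machine with words of $\Theta(\log n)$ bits.
\end{thm}

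Our approach has some resemblance to the work of Chudnovsky, Edwards, Kim, Scott and Seymour~\cite{dijoins} on disjoint dijoins.
They study a digraph together with a second, much simpler, set of edges. They discard the digraph and keep only its {\em outsets}
(the sets of vertices that no edge enters), together with an uncrossing axiom that these satisfy. In the planar case they also take a cycle
that uses the second set of edges minimally, and shortcut it along directed paths. We use no theorem of~\cite{dijoins}, but both steps have analogues here.
Our digraph is drawn in a disc, and the second set of edges is a vortex on the boundary. We keep only the intersections of certain
outsets with the boundary, and an uncrossing axiom for them (section 4). Shortcutting then shows that the vortex
can add very little to these sets (section 6).

Section 2 reduces \ref{mainthm} and \ref{oracle} to nearly embeddable digraphs. Section 3 constructs labels for families of sets on a line.
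The planar case is proved in section 5, and the proof is completed in section 7.

\section{Succinct matrices}

We begin with the structure theorem. A {\em surface} is compact and connected, and has no boundary.
A graph or digraph is {\em $k$-nearly embeddable} if, after deleting at most $k$ vertices, it can be written as
$G_0\cup G_1\cup\cdots\cup G_s$ with $s\le k$, where
\begin{itemize}
\item $G_0$ is drawn in a surface of Euler genus at most $k$, in which there are $s$ disjoint closed discs (the {\em holes}), each meeting the drawing
only in vertices on its boundary;
\item $G_1,\ldots,G_s$ are pairwise vertex-disjoint, and $V(G_0)\cap V(G_i)$ is the set $\Omega_i$ of vertices on the boundary of the $i$th hole; and
\item each $G_i$ with $i\ge 1$ has a path-decomposition with bags of size at most $k$, indexed by the vertices of $\Omega_i$ in their order around the hole,
with each bag containing its index.
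\end{itemize}
The {\em torso} at a node of a tree-decomposition is obtained from the subgraph induced on its bag by making the intersection with each neighbouring bag a clique.
Robertson and Seymour~\cite{gm16} proved the following. (The last assertion follows from the rest, on increasing $k$, since nearly embeddable graphs have
bounded cliques.)

\begin{thm}\label{structure}
For every $h$ there exists $k\ge 1$ such that every graph with no $K_h$ minor has a tree-decomposition in which every torso is $k$-nearly embeddable,
and neighbouring bags have at most $k$ common vertices.
\end{thm}

All our matrices have entries $0$ and $1$. The {\em reachability matrix} of a digraph has a $1$ in position $(u,v)$ when $u$ reaches $v$.
A class of matrices is {\em succinct} if there are a finite alphabet, a finite automaton and a constant $c$ with the following property.
For every matrix in the class, every $N\ge 2$, and every choice of at most $N$ rows and at most $N$ columns, the chosen rows and columns can be given words,
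all of the same length and of length at most $c\log N$, such that the automaton, reading the words of a row and a column in parallel, accepts
exactly when their entry is $1$.

When we say that a matrix is succinct, we mean that the class of all matrices arising under the hypotheses in force, with the parameters fixed, is succinct.
A digraph is succinct if its reachability matrix is. Sections 3--7 prove:

\begin{thm}\label{nearthm}
For fixed $k$, the $k$-nearly embeddable digraphs are succinct.
\end{thm}

First we deduce the main results from this. We need three lemmas.

\begin{thm}\label{closure}
The following matrices are succinct:
\begin{itemize}
\item those obtained from succinct matrices by transposing, deleting or repeating rows or columns, or adding zero rows or columns;
\item entrywise Boolean functions of boundedly many succinct matrices;
\item block-diagonal matrices with all blocks from one succinct class; and
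\item matrices with a $1$ in position $(a,b)$ exactly when $\phi(a)\le\psi(b)$, for some real functions $\phi,\psi$.
\end{itemize}
\end{thm}
\Proof
We may pad words with a letter that the automaton ignores. The first assertion is clear. For the second, take products of the alphabets and the automata,
and record the Boolean function in the first letter. For the third, at most $2N$ blocks matter, and we begin each word with the number of its block.
For the fourth, write in binary the rank of each of the at most $2N$ relevant values. This proves \ref{closure}.~\bbox

\begin{thm}\label{delete}
Let $X\subseteq V(G)$ be the union of the vertex sets of boundedly many directed paths. If $G\setminus X$ is succinct then so is $G$.
\end{thm}
\Proof
Let $Q$ be one of the paths. There is a directed walk from $u$ to $v$ that meets $Q$ if and only if the first vertex of $Q$ that $u$ reaches is no later than the
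last vertex of $Q$ that reaches $v$, both existing. So the result follows from \ref{closure}.~\bbox

\begin{thm}\label{weights}
Let $G$ belong to a succinct class, and let some of its vertices $v$ have weights $w(v)>0$, with sum $W$. Then these vertices have labels of length
$O(1+\log(W/w(v)))$ that determine reachability between them, by a rule depending only on the class.
\end{thm}
\Proof
Only $2^{O(m\log m)}$ different $m\times m$ matrices can be formed by choosing rows and columns, with repetition, from the matrices of the class. Fix $m$ such that this
is less than $2^{m^2}$. Then no $m$ columns carry all $2^m$ possible rows. By the Sauer--Shelah lemma~\cite{sauer}, any $M$ columns carry at most $(M+1)^m$
different rows. The same holds with rows and columns exchanged.

Let the {\em rank} of $v$ be the least integer $j\ge 0$ with $w(v)\ge 2^{-2^j}W$, and let $V_j$ be the set of vertices of rank $j$. Thus $|V_j|\le 2^{2^j}$.
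Call two vertices {\em $j$-equivalent} if they reach the same members of $V_j$ and are reached by the same members of $V_j$.
There are $2^{O(2^j)}$ equivalence classes. Choose a representative of each, and give the representatives and the members of $V_j$ row and column words of length $O(2^j)$,
as in the definition of succinctness. Call these the {\em $j$-words}.

The label of a vertex of rank $j$ consists of its own $j$-words and, for each $i<j$, the $i$-words of its representative under $i$-equivalence.
Its length is $O(2^j)=O(1+\log(W/w(v)))$. Given two labels, we use the $i$-words, where $i$ is the smaller of the two ranks. This proves \ref{weights}.~\bbox

The next argument uses heavy paths and telescoping lengths, in the manner of~\cite{agkr}.

\bigskip
\noindent{\bf Proof of \ref{mainthm} and \ref{oracle}, assuming \ref{nearthm}.}
Take a tree-decomposition as in \ref{structure}, choose a root, and assign each vertex of $R$ to a node whose bag contains it. At each node with a child, select a child whose subtree has the most
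vertices assigned to it. The edges to selected children partition the nodes into {\em heavy paths}.

Form a rooted tree $\mathcal{T}$ whose members are the heavy paths, the nodes, and the vertices in $R$. The children of a heavy path are its nodes. The children
of a node $x$ are the heavy paths starting at unselected children of $x$, and the vertices assigned to $x$. For a member $C$, let $w(C)$ be the number of vertices of $R$ at or below $C$
in $\mathcal{T}$. Passing to an unselected child at least halves the number of assigned vertices in the subtree, so each vertex of $R$ has depth $O(\log n)$ in $\mathcal{T}$.

Each member $C$ other than the root has a set $Z(C)$ of at most $2k$ {\em ports}, as follows. The ports of a node are the vertices that its bag shares with the bags of its neighbours on its heavy path.
The ports of a heavy path are the vertices that its top bag shares with the parent bag. The only port of $v\in R$ is $v$.

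\step{1}{For each member $A$ with children, there is a digraph $G_A$, from a fixed succinct class, that contains the ports of all children of $A$ and has the same reachability
between them as $G$.}
If $A$ is a node, let $G_A$ have the bag of $A$ as its vertex set, with an edge from $u$ to $v$ whenever $u,v$ are adjacent in the torso and $u$ reaches $v$ in $G$.
If $A$ is a heavy path, let $G_A$ have vertex set $\bigcup_{x\in A}Z(x)$, with an edge from $u$ to $v$ whenever they lie in a common set $Z(x)$ and $u$ reaches $v$ in $G$.
In both cases, a directed path of $G$ that meets $V(G_A)$ just in its two ends gives an edge of $G_A$, and so reachability is preserved. In the first case $G_A$ is $k$-nearly embeddable.
In the second, the sets $Z(x)$ form a path-decomposition, and so $G_A$ becomes $(2k+1)$-nearly embeddable when we add an isolated vertex to index each bag. By \ref{nearthm}, this proves (1).

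\medskip
Give each vertex $z$ of $G_A$ as weight the sum of $w(C)$ over the children $C$ of $A$ with $z\in Z(C)$, and apply \ref{weights} to the vertices of positive weight. The total weight is at most $2kw(A)$.
Number the children of $A$ in order of decreasing $w$; then a child $C$ with $w(C)>0$ has number at most $w(A)/w(C)$.

Let $v\in R$. For each parent $A$ and child $C$ on the path of $\mathcal{T}$ from the root to $v$, the label of $v$ records
\begin{itemize}
\item the number of $C$;
\item the labels in $G_A$ of the ports of $C$; and
\item which of these ports $v$ reaches, and which of them reach $v$.
\end{itemize}
With punctuation, this takes $O(1+\log(w(A)/w(C)))$ bits, and the sum along the path is $O(\log n)$.

Let $u,v\in R$. If their sequences of numbers are equal then $u=v$. Otherwise, the first difference occurs at distinct children $C,C'$ of some $A$, with $u$ at or below $C$ and $v$ at or below $C'$.
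By the separation property of tree-decompositions, a directed path from $u$ to $v$ meets $Z(C)$, and from there on it meets $Z(C')$. So $u$ reaches $v$ if and only if there exist $z\in Z(C)$ and $z'\in Z(C')$
such that $u$ reaches $z$, $z$ reaches $z'$, and $z'$ reaches $v$. The labels determine this, which proves \ref{mainthm}.

Now take $R=V(G)$, and write the sequence of numbers at the start of each label. Decoding takes boundedly many operations of the following kinds on strings of length $O(\log n)$:
finding the first difference of two strings, counting punctuation marks in a prefix, locating the $i$th mark, extracting a substring, and running a fixed automaton.
Cut the strings into boundedly many pieces of at most $\lceil(\log n)/4\rceil$ bits. Then each operation takes constant time, using shifts and tables with $O(\sqrt n)$ entries.
The labels and tables occupy $O(n)$ words. This proves \ref{oracle}.~\bbox

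\section{Dividing a line}

A {\em chord} is a two-element subset of $\R$. Chords $\{x,y\}$ and $\{x',y'\}$ {\em cross} if $x<x'<y<y'$. A finite set $\Gamma$ of chords is {\em $k$-sparse} if it is the union of $k$ sets, in each of which
the chords are pairwise disjoint and do not cross.

A {\em division} is a partition of $\R$ into finitely many intervals, its {\em parts}. Two distinct parts are {\em adjacent} (for $\Gamma$) if some chord of $\Gamma$ has an end in each.
The {\em degree} of a part is the number of parts adjacent to it, and the degree of the division is the largest degree of a part.

The next lemma is a simple case of the merging argument of Guillemot and Marx~\cite{gm}. The idea of storing boundedly many bits for each of logarithmically many
partitions is taken from the adjacency labels for graphs of bounded twin-width~\cite{tww}.

\begin{thm}\label{levels}
Let $\Gamma$ be $k$-sparse, and let $M$ be a set of at most $N$ points of $\R$, where $N\ge 2$. Then there are divisions $\mathcal{D}_0,\ldots,\mathcal{D}_q$ with $q=O(\log N)$, all of degree at most $32k$, such that
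$\mathcal{D}_0=\{\R\}$, each part of $\mathcal{D}_i$ is the union of one or two parts of $\mathcal{D}_{i+1}$ for $i<q$, and each part of $\mathcal{D}_q$ contains at most one point of $M$.
\end{thm}
\Proof
Consider a division with $m\ge 2$ parts and degree at most $32k$. Its adjacency graph is the union of $k$ outerplanar graphs, and so has fewer than $2km$ edges. Hence fewer than $m/4$ parts have degree at least $16k$.
Choose $\lfloor m/2\rfloor$ disjoint pairs of consecutive parts, and call a pair {\em light} if both its parts have degree less than $16k$. At least $\lfloor m/2\rfloor-m/4\ge m/12$ pairs are light, and merging any of the light
pairs keeps the degree at most $32k$.

Start with a division in which each part contains at most one point that is in $M$ or is an end of a chord. Its degree is at most $k$. While there are more than $12N$ parts, some light pair
is disjoint from $M$, and we merge it. Let the result be the last division of our sequence. To obtain the earlier ones, repeatedly merge all light pairs. Each round multiplies the number of parts by at most $11/12$.
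This proves \ref{levels}.~\bbox

Let $\mathcal{S}$ be a family of subsets of a finite set $\Omega\subseteq\R$. A division is {\em $d$-good} for $\mathcal{S}$ if each part $X$ can be given a list of at most $d$ sets, its {\em patterns}, such that for every $S\in\mathcal{S}$
there are at most $d$ parts $X$ for which $S\cap X$ is not a pattern of $X$. We call these parts {\em exceptional} for $S$. For a function $f$, we say that $\mathcal{S}$ is {\em $(k,f)$-controlled} if there is a $k$-sparse set $\Gamma$ such that, for all $\Delta$,
every division of degree at most $\Delta$ for $\Gamma$ is $f(\Delta)$-good for $\mathcal{S}$.

\begin{thm}\label{line}
Fix $k$ and $f$, and let $\mathcal{S},\mathcal{S}'$ be $(k,f)$-controlled. Then the matrix on $\mathcal{S}\times\mathcal{S}'$ with a $1$ in position $(S,S')$ when $S\cap S'\ne\emptyset$ is succinct.
\end{thm}
\Proof
Take at most $N$ members of each family. For each pair of them, one from each family, that intersect, put a common point into a set $M$. Apply \ref{levels} to $M$ and the union of the two sets of chords. We obtain $O(\log N)$ divisions, all
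$d$-good for both families, where $d=f(64k)$. Regard their parts as the nodes of a rooted tree, with level $i$ formed by $\mathcal{D}_i$.

Say that a node is {\em active} for a set $S$ if all its proper ancestors are exceptional for $S$. Each level after the first has at most $2d$ active nodes. The $i$th letter of the word of $S$ lists the active nodes $X$ of level $i$,
giving for each of them
\begin{itemize}
\item the position of its parent in the previous list, and which child it is;
\item the number of the pattern $S\cap X$, unless $X$ is exceptional;
\item which patterns of $X$ for the other family meet $S\cap X$; and
\item on the last level, whether $S\cap X\cap M$ is nonempty.
\end{itemize}
There are boundedly many possible letters. An automaton reading the words of $S$ and $S'$ can remember which entries of the two current lists name the same node. It accepts if, at some node $X$ active for both,
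one of $S\cap X,S'\cap X$ is a pattern that the other meets, or $X$ is on the last level and both sets meet $X\cap M$.

If it accepts then $S\cap S'\ne\emptyset$. Conversely, if $S\cap S'\ne\emptyset$, choose $t\in S\cap S'\cap M$, and follow the nodes containing $t$ down from the root. Stop at the first that is not exceptional for one of $S,S'$, or at the last level if there is no such node.
This node is active for both sets, and the automaton accepts there. This proves \ref{line}.~\bbox

\section{Outsets in a disc}

Let $H$ be a digraph drawn in a closed disc, and let $\Omega$ be a set of vertices on the boundary. We identify the boundary, less one point not in $\Omega$, with $\R$.
The {\em trace} of $v\in V(H)$ is the set $S(v)$ of members of $\Omega$ that $v$ reaches. Thus it is the intersection with $\Omega$ of an outset of the reverse of $H$.
In this section we prove:

\begin{thm}\label{traces}
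There is a function $f$ such that the family of traces of every digraph drawn in a disc is $(3,f)$-controlled.
\end{thm}

A {\em gap} of a finite set $S\subseteq\R$ is an open interval whose ends are consecutive members of $S$. A family $\mathcal{S}$ of subsets of $\Omega$ is {\em non-piercing} if
\begin{center}
whenever $S,S'\in\mathcal{S}$ and $S$ meets a gap $\gamma$ of $S'$, we have $S\setminus\gamma\subseteq S'$.
\end{center}
(The name is borrowed from a similar condition on plane regions~\cite{rr}.) This is the only property of traces needed for \ref{traces}.

\begin{thm}\label{axiom}
The family of traces is non-piercing.
\end{thm}
\Proof
Let $U,U'$ be the sets of vertices reached by $v,v'$ respectively. A directed path from $v$ to a vertex outside $U'$ avoids $U'$. So any two vertices of $U\setminus U'$ are joined by a path (not necessarily directed) that avoids $U'$,
while any two vertices of $U'$ are joined by a path within $U'$. Disjoint paths in a disc cannot have ends that alternate around the boundary. Hence $S(v)\setminus S(v')$ cannot have one member inside a gap of $S(v')$ and another outside it.
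This proves \ref{axiom}.~\bbox

A {\em nest} is a family of intervals $I_t\;(t\in\Omega)$ of the ordered set $\Omega$, such that
\begin{itemize}
\item either each $I_t$ has last member $t$, or each $I_t$ has first member $t$; and
\item if $t\in I_{t'}$ then $I_t\subseteq I_{t'}$.
\end{itemize}
For $p\in\Omega$ we write $C(p)=\{t\in\Omega:p\in I_t\}$. A {\em segment} of the nest is the intersection of some $C(p)$ with a closed interval that has $p$ as one end.

\begin{thm}\label{nest}
For every nest there is a $1$-sparse set of chords with the following property. Let $X$ be a part of degree at most $\Delta$ in some division. For $p\in\Omega$ in a part $Y$ different from and not adjacent to $X$,
the set $C(p)\cap X$ depends only on $Y$, and it takes at most $\Delta+1$ values as $Y$ varies.
\end{thm}
\Proof
By symmetry we assume that $t$ is the last member of $I_t$. Choose $\lambda(t)$ slightly to the left of the first member of $I_t$, with the displacement increasing with $t$.
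If $\lambda(t')<t<t'$ then $I_t\subseteq I_{t'}$, and so $\lambda(t')<\lambda(t)$. Thus the chords $\{\lambda(t),t\}$ form a $1$-sparse set.
Now $t\in C(p)$ if and only if $\lambda(t)<p\le t$. If $Y$ is to the right of $X$ then $C(p)\cap X$ is empty. If $Y$ is to the left, then $C(p)\cap X$ consists of those $t\in X\cap\Omega$ for which $\lambda(t)$ lies in a neighbour of $X$ to the left of $Y$.
This is determined by the number of such neighbours, and is empty when there are none. This proves \ref{nest}.~\bbox

\begin{thm}\label{segments}
For every non-piercing family $\mathcal{S}$ there are three nests such that each member of $\mathcal{S}$ is the union of at most five of their segments.
\end{thm}
\Proof
By a gap we mean a gap of some member of $\mathcal{S}$. Let $I_t$ be the set of $x\in\Omega$ with $x\le t$ such that every gap containing $t$ contains $x$. These sets form a nest. The second nest is defined in the same way with $x\ge t$.

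Let $S\in\mathcal{S}$ be nonempty, and let $p\in S$. A point of $\Omega\setminus S$ between $p$ and $\max S$ lies in a gap that does not contain $p$. So for the first nest,
$C(p)\cap[p,\max S]\subseteq S$. If $S$ meets no gap, equality holds with $p=\min S$, and $S$ is a segment.

Otherwise, among the gaps that $S$ meets, let $\gamma_R$ have the largest left end, $u$ say, and let $\gamma_L$ have the smallest right end, $v$ say. Let $p$ be the first member of $S$ after $u$.
If $t\in S$ and $t\ge p$, then every gap containing $t$ has left end at most $u$, and so contains $p$. Hence $S\cap(u,\infty)$ is a segment of the first nest. Similarly $S\cap(-\infty,v)$ is a segment of the second.

It remains to cover $S\cap[v,u]$ when $v\le u$. Choose $S_L,S_R\in\mathcal{S}$ having $\gamma_L,\gamma_R$ respectively as gaps. Call a gap of $S$ {\em regular for $S$} if both its ends are in $[v,u]$ and neither $S_L$ nor $S_R$ meets it.
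Each of $S_L,S_R$ meets at most one gap of $S$, so at most two gaps of $S\cap[v,u]$ are not regular. Also $S\cap[v,u]\subseteq S_L\cap S_R$, so a regular gap is a gap of $S_L$ and of $S_R$.

\step{1}{If $\delta$ is regular for $S$, and $Z\in\mathcal{S}$ meets $\delta$, then $S$ meets no gap of $Z$.}
We have $Z\setminus\delta\subseteq S_L\cap S_R$, and so $Z$ is disjoint from $\gamma_L$ and $\gamma_R$. Thus $S\setminus Z$ has members on both sides of a point of $Z\cap\delta$, and is not included in any gap of $Z$.
Since $\mathcal{S}$ is non-piercing, this proves (1).

\step{2}{Let $\delta$ be regular for $S$, and let $\delta'$ be regular for $S'$. If one end of $\delta'$ lies in $\delta$ then so does the other.}
Let the ends of $\delta'$ be $y\in\delta$ and $y'$, and suppose that $y'\notin\delta$. Since $S'$ meets $\delta$, (1) shows that $\delta'$ contains no end of $\delta$. So $y'$ is an end of $\delta$, and by symmetry we assume it is the left end.
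Let $\gamma'_L,S'_L$ be the gap and set chosen for $S'$. The gap $\gamma'_L$ lies to the left of $y'$ and contains a point of $S'$. This point is in $S$, because $S'\setminus\delta\subseteq S$. So $S$ meets a gap of $S'_L$.
But $S'_L$ contains $y$, and therefore meets $\delta$, contrary to (1). This proves (2).

\medskip
Make a graph on $\Omega$ by joining the ends of every gap that is regular for some member of $\mathcal{S}$. By (2), each point has at most one neighbour on each side, so the components are increasing paths. Also by (2), if a point lies strictly between
the ends of an edge then so does its whole component. Let $I''_t$ be the interval of $\Omega$ from the first point of the component of $t$ up to $t$. It follows that these intervals form a nest, and that the vertex set of
each subpath of a component is a segment of it. Since $S\cap[v,u]$ is the union of at most three such sets, this proves \ref{segments}.~\bbox

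\noindent{\bf Proof of \ref{traces}.}
Take three nests as in \ref{axiom} and \ref{segments}, and let $\Gamma$ be the union of the corresponding sets of chords from \ref{nest}. Take a division of degree at most $\Delta$. The patterns of a part $X$ are all unions of the at most $3(\Delta+1)$ sets
given by \ref{nest}, including the empty union. Consider a segment obtained from $C(p)$ and the interval with ends $p,q$. If $X$ contains neither $p$ nor $q$, and is not adjacent to the part containing $p$, then the intersection of $X$ with the segment is empty or is $C(p)\cap X$.
So each trace has at most $5(\Delta+2)$ exceptional parts. This proves \ref{traces}.~\bbox

\section{Planarity}

In this section we prove:

\begin{thm}\label{planar}
Planar digraphs are succinct.
\end{thm}

A digraph is {\em rooted at $r$} if it is acyclic, $r$ has indegree zero, and every vertex reaches some vertex that $r$ reaches. Its {\em root matrix} consists of the columns of the reachability matrix that correspond to vertices reached by $r$.
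The following reduction is Thorup's layering~\cite{thorup}.

\begin{thm}\label{layers}
Let $\Sigma$ be a surface. If the root matrices of the rooted digraphs drawn in $\Sigma$ are succinct, then all digraphs drawn in $\Sigma$ are succinct.
\end{thm}
\Proof
Let $G$ be drawn in $\Sigma$. By \ref{closure} we may contract its strong components and treat its components separately, and so we assume it is acyclic and connected. Add a new vertex $r_0$, with one edge from $r_0$ to an old vertex.
Let $Z_0=\{r_0\}$. For odd $i$ let $Z_i$ be the set of vertices reached from $Z_{i-1}$, and for even $i>0$ let it be the set of vertices that reach $Z_{i-1}$. The sets $L_i=Z_i\setminus Z_{i-1}\;(i\ge 1)$ partition the old vertices.
An edge between two of them joins consecutive sets, and has its tail in the even one. So a directed path uses at most one such edge.

Let $G_i$ be obtained from the subdigraph induced on $Z_{i+1}$ by contracting the connected set $Z_{i-1}$ to a vertex $r$. It can be drawn in $\Sigma$. For odd $i$, it is rooted at $r$, and the other vertices that $r$ reaches are those in $L_i$.
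For even $i$ the same holds for the reverse of $G_i$.

Take a directed path between old vertices, and let $i$ be least such that it meets $L_i$. Then it is a path of $G_i\setminus r$. It ends in $L_i$ if $i$ is odd, and starts in $L_i$ if $i$ is even. So the reachability matrix of $G$ is the entrywise maximum of two
block-diagonal matrices, padded with zeros. The blocks of the first are submatrices of root matrices, with rows $L_i\cup L_{i+1}$ and columns $L_i$, for odd $i$. The blocks of the second are transposes of such submatrices, for even $i$.
By \ref{closure}, this proves \ref{layers}.~\bbox

Now let $G$ be drawn in the sphere and rooted at a vertex $r$ of degree one. Let $B$ be the set of vertices that $r$ reaches, and let $H$ be the subdigraph induced on $B$. The {\em left search} is the depth-first search of $H$ from $r$ in which the edges
leaving each vertex are scanned in clockwise order, starting from the edge by which that vertex was found. The {\em right search} uses anticlockwise order. Let $T_1,T_2$ be their trees. (These are the trees of leftmost and rightmost paths used in~\cite{bmt}.)
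Since $H$ is acyclic, each search has the following standard properties.
\begin{itemize}
\item When the scan of an edge is complete, every vertex reached by its head has been found. If the head had been found already, this is true before the scan begins.
\item If $v$ reaches $b$, and $v$ is found before $b$, then $b$ is a descendant of $v$.
\end{itemize}
We count each vertex as a descendant of itself.

\begin{thm}\label{twotrees}
With this notation, let $a\in V(G)\setminus B$, let $A$ be the set of vertices outside $B$ that $a$ reaches, and let $C$ be the set of heads of edges from $A$ to $B$.
Then there exists $C'\subseteq C$ with $|C'|\le 2$, such that every vertex of $B$ reached by $a$ is either reached by a member of $C'$, or is a descendant in $T_1$ or $T_2$ of a member of $C$.
\end{thm}
\Proof
For $b\in B\setminus\{r\}$, let $D(b)$ be the subdigraph of $H$ induced on the vertices that reach $b$. It is connected, and contains every edge of $H$ whose head it contains. An {\em angle} of $D(b)$ is a pair of its edges that are consecutive, in clockwise order, at some vertex.
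(At a vertex of degree one the two edges are equal.) The {\em type} of an angle is (in, in), (in, out), (out, in) or (out, out), according to the directions of the two edges at that vertex.

\step{1}{The boundary walk of each face of $D(b)$ consists of two directed paths from an angle of type (out, out) to an angle of type (in, in). The intermediate angles have type (in, out) on one path, and (out, in) on the other.}
Let $D(b)$ have $\nu$ vertices, $\epsilon$ edges and $\phi$ faces. Each vertex other than $r$ and $b$ has at least two angles of mixed type. Each face has an angle of type (in, in) and one of type (out, out), since there is no closed directed walk.
There are $2\epsilon=2(\nu-2)+2\phi$ angles altogether, so each face has exactly one of each. This proves (1).

\medskip
Call the two paths in (1) the {\em left} and {\em right} paths of the face, respectively. Since $A$ induces a connected subdigraph, it lies in one face $\Lambda(b)$ of $D(b)$.

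Say that $b\in B$ is {\em bad} if $a$ reaches it, but it is not a descendant of a member of $C$ in $T_1$ or in $T_2$. Choose $C'\subseteq C$ minimal such that every bad vertex is reached from $C'$, and suppose that $|C'|\ge 3$.
For each $v\in C'$ there is a bad vertex $b_v$ reached by $v$ and by no other member of $C'$. Since $v$ belongs to $D(b_v)$ and has a neighbour in $A$, it lies on the left or right path of $\Lambda(b_v)$.
By symmetry we may assume that two members $v_1,v_2$ of $C'$ lie on their left paths. Write $b_i$ for $b_{v_i}$, numbered so that the left search finds $b_1$ before $b_2$. Let $D=D(b_2)$ and $\Lambda=\Lambda(b_2)$.

Since $v_1$ does not reach $b_2$, no vertex reached by $v_1$ is in $D$. As $v_1$ has a neighbour in $A$, it follows that $b_1$ lies in $\Lambda$. Let $x$ be the last vertex in $D$ on the path of $T_1$ from $r$ to $b_1$, and let $e$ be the next edge of this path.
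Then $x\ne r$, and $e$ leaves $x$ within an angle $(g,g')$ of $\Lambda$. When the scan of $e$ begins, $b_1$ has not been found, and so neither has $b_2$.

\step{2}{The angle $(g,g')$ has type (in, out), and $x$ precedes $v_2$ on the left path of $\Lambda$.}
The edge by which $x$ was found belongs to $D$. So if $g$ leaves $x$, it is scanned before $e$, and then $b_2$ is found before the scan of $e$ begins, a contradiction. Thus $g$ enters $x$, and the angle lies on the left path of $\Lambda$.
Since $x$ reaches $b_1$ and $v_2$ does not, $v_2$ does not reach $x$. So $x$ precedes $v_2$ on this path, and in particular the angle is not of type (in, in). This proves (2).

\medskip
An edge of $H$ that leaves a vertex of $D$ within an angle of $D$ has its head outside $D$, and so $b_2$ is not found during its scan. Hence $b_2$ has still not been found when the scan of $g'$ begins. It follows that the head $x'$ of $g'$ has not been found either,
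and so $x'$ is found by $g'$. If $x'\ne v_2$, the only edges scanned at $x'$ before the next edge of the left path lie within an angle of $\Lambda$, and the argument repeats. Therefore $v_2$ is found before $b_2$.
(They are distinct, because $b_2$ is bad.) But then $b_2$ is a descendant of $v_2$ in $T_1$, a contradiction. This proves \ref{twotrees}.~\bbox

\noindent{\bf Proof of \ref{planar}.}
By \ref{layers} it suffices to treat the root matrix of a rooted planar digraph $G$. By adding a new root joined to the old one, we may assume the root has degree one. We use the notation above.
By \ref{bmt} and \ref{closure}, $H$ is succinct, and this deals with the rows in $B$.

For $i=1,2$, let $G_i$ be obtained from $G$ by deleting the edges of $H$ not in $T_i$. The boundary of a thin neighbourhood of $T_i$ is a simple closed curve that crosses once each edge from $V(G)\setminus B$ to $B$, and otherwise avoids $G_i$.
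Subdivide these edges at the crossings, and let $\Omega$ be the set of new vertices. We obtain two digraphs drawn in discs, each with $\Omega$ on its boundary. For $a\notin B$ and $b\in B$, $a$ reaches $b$ in $G_i$ if and only if the trace of $a$ in the outer digraph meets
the trace of $b$ in the reverse of the inner one. By \ref{traces} and \ref{line}, the matrix of this relation is succinct.

By \ref{twotrees}, $a$ reaches $b$ in $G$ if and only if it does so in $G_1$ or $G_2$, or one of at most two vertices, depending only on $a$, reaches $b$ in $H$. By \ref{closure}, this proves \ref{planar}.~\bbox

\section{Wires}

Let $H$ be drawn in a disc, with $\Omega\subseteq\R$ on its boundary as before. Let $G$ be obtained from $H$ by adding edges, called {\em wires}, between members of $\Omega$.
If every point of $\R\setminus\Omega$ lies between the ends of at most $k$ wires, we call $G$ a {\em $k$-wired disc}. Our object in this section is:

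\begin{thm}\label{wired}
For fixed $k$, the $k$-wired discs are succinct.
\end{thm}

For $x,y\in\Omega$, we write $x\to y$ if $x$ reaches $y$ in $H$. A {\em route} is a sequence of members of $\Omega$ in which each step from a term $x$ to the next term $y$ is a wire or satisfies $x\to y$.
We need the following familiar fact (see~\cite{subramanian}), which holds because the two paths in question must meet.

\begin{thm}\label{cross}
Let $x,x',y,y'\in\Omega$ occur in this order around the disc, in either direction, where consecutive terms may be equal. If $x\to y$ and $x'\to y'$, then $x\to y'$ and $x'\to y$.
\end{thm}

A route can alternate between $H$ and the wires many times. The next lemma says that when it passes through one interval, on its way between two others, it can either be shortcut or must use one of a few fixed wires.

\begin{thm}\label{bounce}
In a $k$-wired disc, let $X,Y,Z$ be pairwise disjoint intervals of $\Omega$. Then there exists $P\subseteq Y$ with $|P|\le 2k$, such that for every route $x,y_1,\ldots,y_m,z$ with $m\ge 1$, $x\in X$, $y_1,\ldots,y_m\in Y$, $z\in Z$,
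$x\to y_1$ and $y_m\to z$, either $x\to z$ or some $y_i$ is in $P$.
\end{thm}
\Proof
Order $X\cup Y\cup Z$ by going around the disc in the direction that meets $X,Y,Z$ in turn. For each $x\in X$ with $S(x)\cap Y\ne\emptyset$, let $\mu(x)$ be the last member of $S(x)\cap Y$. By \ref{cross} we have:

\step{1}{If $y\in Y$ and $w\in Y\cup Z$ satisfy $y\le\mu(x)<w$ and $y\to w$, then $x\to w$, and consequently $w\notin Y$.}
We may assume that $\mu$ takes some value. Let $c_1=\mu(x_1)$ be the largest, and let $c_2=\mu(x_2)$ be the second largest if there is one. Let $P$ be the set of heads of the wires within $Y$ that have tail at most $c_j$ and head greater than $c_j$, for $j=1$ or $2$.
Then $|P|\le 2k$. Take a route as in the statement, and assume that $x\to z$ fails.

\step{2}{There exists $j$ with $y_1\le c_j<y_m$.}
Certainly $y_1\le\mu(x)$. If $\mu(x)=c_j$ for some $j$, then $y_m>c_j$ by (1), since $y_m\to z$. Otherwise $\mu(x)<c_2$. Suppose that $y_m\le c_2$. Then $x_1<y_m<c_1<z$, and so $y_m\to c_1$ by \ref{cross}.
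This contradicts (1) applied to $x_2$, and proves (2).

\medskip
By (2), some step of the route within $Y$ goes from a point at most $c_j$ to a point greater than $c_j$. By (1) applied to $x_j$, this step is a wire, and so its head is in $P$. This proves \ref{bounce}.~\bbox

For $v\in V(G)$, let $\bar S(v)$ be the set of members of $\Omega$ that $v$ reaches in $G$. We continue to write $S(v)$ for the trace in $H$.

\begin{thm}\label{closed}
For every $k$ there is a function $f$ such that, in every $k$-wired disc, the family of all sets $\bar S(v)$ is $(7,f)$-controlled.
\end{thm}
\Proof
For $t\in\Omega$, let $I_t$ be the interval of $\Omega$ from the first point $x$ with $x\to t$ up to $t$. Let $I'_t$ be the interval from $t$ up to the last point $y$ with $t\to y$.
By \ref{cross}, each of these families is a nest, and for $x\le t$ we have $x\to t$ if and only if $x\in I_t$ and $t\in I'_x$. Reversing the order of $\Omega$ gives two more nests.
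Let $\Gamma$ consist of the chords given by \ref{nest} for these four nests, and the chords given by \ref{traces} for the traces in $H$. Then $\Gamma$ is $7$-sparse.

Take a division of degree at most $\Delta$. It is $d$-good for the traces in $H$, where $d$ depends only on $\Delta$.

\step{1}{Each part $X$ has a list of at most $2\Delta+2$ sets that contains every nonempty set $S(x)\cap X$, where $x\in\Omega$ lies in a part different from and not adjacent to $X$.}
Suppose that $x$ is to the left of $X$, and $x\to t$ for some $t\in X$. Then $t\in I'_x$. By \ref{nest}, applied to the second nest and the part containing $x$, it follows that $X\cap\Omega\subseteq I'_x$.
Hence $S(x)\cap X=\{t'\in X\cap\Omega:x\in I_{t'}\}$, and by \ref{nest} there are at most $\Delta+1$ possibilities for this set. The case when $x$ is to the right is symmetric. This proves (1).

\medskip
Let the {\em seeds} of a part $X$ be the following sets:
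\begin{itemize}
\item the patterns of $X$ for the traces in $H$;
\item the sets listed in (1);
\item the sets $\{t\}$, where $t\in X$ is the head of a wire with tail outside $X$; and
\item the sets $\{t\}$ with $t\in P$, where $P$ is given by \ref{bounce} for $X'\cap\Omega$, $X\cap\Omega$ and $X''\cap\Omega$, for each ordered pair $X',X''$ of distinct parts adjacent to $X$.
\end{itemize}
Each part has at most $\sigma=d+2\Delta+2+2k+2k\Delta^2$ seeds.

\step{2}{Let $v\in V(G)$, and let $X$ be a part such that neither $X$ nor any part adjacent to it is exceptional for $S(v)$. Let $t\in\bar S(v)\cap X$. Then $X$ or a part adjacent to it has a seed that is included in $\bar S(v)$
and contains a vertex that reaches $t$ in $G$.}
Choose a route $t_0,\ldots,t_m$ with $t_0\in S(v)$ and $t_m=t$, and with $m$ minimum. All its terms are in $\bar S(v)$ and reach $t$. Call a part {\em near} if it is $X$ or is adjacent to $X$.
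If $t_0$ is in a near part $Y$, then the seed $S(v)\cap Y$ is as required. If some step enters a near part from outside by a wire, or from a non-adjacent part, then a seed of the third or second kind is as required.
So we may assume that $t_0$ is not in a near part, and that every step entering a near part comes from an adjacent part by a path of $H$.

Let $Y$ be the part from which the route last enters $X$. Then $Y$ is near. Choose $i$ minimum with $t_i,\ldots,t_m\in X\cup Y$. Thus $i\ge 1$, and these terms include members of both $X$ and $Y$.
Choose $j>i$ minimum such that $t_j$ is not in the same part as $t_i$. Then $t_{i-1},t_i,t_j$ lie in three different parts, and the second of these is near and is adjacent to the other two. Moreover $t_{i-1}\to t_i$ and $t_{j-1}\to t_j$.
By the minimality of $m$, we do not have $t_{i-1}\to t_j$. So by \ref{bounce}, one of $t_i,\ldots,t_{j-1}$ forms a seed of the fourth kind. This proves (2).

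\medskip
For each part $X$, and each collection of seeds of $X$ and its neighbours, take as a pattern the set of vertices in $X\cap\Omega$ reached in $G$ from the union of the collection. There are at most $2^{(\Delta+1)\sigma}$ patterns.
By (2), $\bar S(v)\cap X$ is one of them for all but at most $d(\Delta+1)$ parts $X$. This proves \ref{closed}.~\bbox

\noindent{\bf Proof of \ref{wired}.}
Consider the last wire of a directed path, if it has one. We see that $u$ reaches $v$ in $G$ if and only if either $u$ reaches $v$ in $H$, or $\bar S(u)$ meets the trace of $v$ in the reverse of $H$.
The matrix of the first relation is succinct by \ref{planar}, and that of the second by \ref{closed}, \ref{traces} and \ref{line}. By \ref{closure}, this proves \ref{wired}.~\bbox

\section{Surfaces}

It remains to cut a surface open along boundedly many directed paths. We use the tree-cotree decomposition of Eppstein~\cite{eppstein}, much as it is used for distances in~\cite{kks}.
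If each component of a forest has a root, a {\em root path} is a path of the forest with a root as one end.

\begin{thm}\label{cut}
Let $J$ be a graph drawn in a surface $\Sigma$ of Euler genus $g$, and let $F$ be a spanning forest of $J$ with $s\ge 1$ components, each with a root. Then there is a graph $K$ drawn in $\Sigma$, whose complement is an open disc,
consisting of the roots, at most $2(g+s)$ root paths of $F$, and at most $g+s$ other edges. Each of these other edges is an edge of $J$ or has its interior disjoint from $J$.
\end{thm}
\Proof
Add edges to the drawing, allowing loops and parallel edges, until every face is an open disc. Extend $F$ to a spanning tree $T$ by adding $s-1$ edges. The duals of the edges not in $T$ form a connected spanning subgraph of the dual graph.
Choose a spanning tree of it, and delete the corresponding edges of the drawing. This merges all the faces into one open disc, and by Euler's formula what remains is $T$ and $g$ more edges.
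So exactly $g+s-1$ remaining edges are not in $F$. Now repeatedly delete a vertex of degree one that is neither a root nor an end of one of these edges. The complement remains an open disc, and the graph $K$ left at the end is as required.
This proves \ref{cut}.~\bbox

\noindent{\bf Proof of \ref{nearthm}.}
Throughout, ``bounded'' means bounded in terms of $k$.

\step{1}{Digraphs drawn in surfaces of Euler genus at most $k$ are succinct.}
By \ref{layers}, we need only consider a digraph $G$ rooted at some $r$. Take a tree directed away from $r$ that spans the vertices reached by $r$, and attach the other vertices by a forest directed towards that tree.
In the resulting spanning tree, every root path is the union of at most two directed paths. With $K$ as in \ref{cut}, the digraph $G\setminus V(K)$ is planar. So (1) follows from \ref{planar} and \ref{delete}.

\medskip
Now let $G$ be $k$-nearly embeddable. Single vertices are directed paths, so by \ref{delete} we may assume that $G=G_0\cup\cdots\cup G_s$ as in the definition. By (1) we may assume that $s\ge 1$ and that each $\Omega_i$ is nonempty.
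Let $\Omega=\Omega_1\cup\cdots\cup\Omega_s$. Let $G_0'$ be the subdigraph of $G_0$ induced on the vertices that reach $\Omega$, or are reached from $\Omega$, in $G_0$. Let $G'=G_0'\cup G_1\cup\cdots\cup G_s$.
Every directed path of $G$ is a path of $G_0$ or of $G'$. So by (1) and \ref{closure}, it suffices to show that $G'$ is succinct.

\step{2}{There is a set $X$, covered exactly by boundedly many directed paths of $G_0'$, with the following properties. The set $X\cap\Omega$ has bounded size, and $\Omega\setminus X$ can be partitioned into boundedly many sets (``runs''),
each an interval of the index order of some $\Omega_i$. Moreover, $G_0'\setminus X$ can be drawn in a disc with $\Omega\setminus X$ on the boundary, so that the vertices of each run are consecutive, and appear in index order or its reverse.}
Take a forest directed towards $\Omega$ that spans the vertices reaching $\Omega$ in $G_0'$, and attach the other vertices of $G_0'$ by a forest directed away from it, so that each component contains exactly one member of $\Omega$.
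Put a new vertex $r_i$ in the $i$th hole, and join it to each member of $\Omega_i$ by an edge (a {\em spoke}) within the hole. With the spokes, the forest has $s$ components, with roots $r_1,\ldots,r_s$.
Let $K$ be as in \ref{cut}, and let $X=V(K)\cap V(G_0')$. Each root path with an edge consists of a spoke and at most two directed paths, and contains just one member of $\Omega$. This gives the assertions about $X$.

The edges of $K$ at $r_i$ divide the other spokes at $r_i$ into boundedly many bundles, each consecutive around $r_i$. Cut the surface along $K$ to obtain a closed disc. (If $K$ is a single point, remove a small open disc around it.)
The spokes of each bundle arrive at the boundary consecutively. Slide each vertex of $\Omega\setminus X$ along its spoke to the boundary, keeping these vertices distinct. Finally, split each bundle where the index order starts again, if necessary, to obtain the runs.
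This proves (2).

\medskip
Let $X'$ be the union of $X$ and all bags indexed by a member of $X\cap\Omega$ or by the first or last member of a run. Then $X'\setminus X$ has bounded size, so by \ref{delete} it suffices to show that $G'\setminus X'$ is succinct.
For each vertex $z\notin X'$ of $G_1\cup\cdots\cup G_s$, the indices of the bags containing $z$ form an interval of a single run.

Use the drawing from (2). For each $\omega\in\Omega\setminus X$, and each $z\notin X'$ in the bag indexed by $\omega$, put a copy of $z$ on the boundary close to the position of $\omega$. When $z=\omega$, we use $\omega$ itself as the copy.
Join the copies of $z$ at consecutive indices by wires in both directions. Represent each edge of $(G_1\cup\cdots\cup G_s)\setminus X'$ by a wire between the copies of its ends at one index whose bag contains both.

Together with $G_0'\setminus X'$, this makes a $(k^2+4k)$-wired disc. The copies of each vertex all reach one another, and identifying them recovers $G'\setminus X'$. So the reachability matrix of $G'\setminus X'$ is a submatrix of that of the wired disc,
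and is succinct by \ref{wired}. This proves \ref{nearthm}, and so completes the proofs of \ref{mainthm} and \ref{oracle}.~\bbox

The labels in \ref{line} and in section 2 store information at each of logarithmically many levels, and they do not come from a bounded number of linear orders. So our argument gives no bound on Boolean dimension,
and the following suggestion of~\cite{fmm}, which would imply \ref{mainthm}, is not settled here.

\begin{thm}\label{bdimq}
{\bf Question:} For fixed $h$, do the posets whose cover graphs have no $K_h$ minor have bounded Boolean dimension?
\end{thm}

\end{document}
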